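\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=2.8cm,vmargin=2.8cm]{geometry}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\rad}{rad}
\renewcommand\le{\leqslant}
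\renewcommand\ge{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Rational lines on cubic hypersurfaces in nineteen variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth cubic hypersurface of dimension at least $17$ over a number field contains a line defined over that field, and that its variety of lines satisfies weak approximation. Brandes and Dietmann required dimension $29$ over the rationals, and Browning, Chan and Rome required dimension $21$.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Birch \cite{Bir}, a form of odd degree over a number field vanishes on a linear space of any prescribed dimension once it has enough variables. The first case beyond points is that of lines on cubic hypersurfaces. Wooley \cite{W} showed that $37$ variables suffice here. Brandes and Dietmann \cite[Theorem~1.1]{BD} lowered this to $31$ for non-singular forms over $\Q$, and with Leep \cite{BDL} they later removed the non-singularity. The best bound in the literature for non-singular forms is $23$, obtained over all number fields by Browning, Chan and Rome \cite{BCR}. We save four more variables.

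\begin{thm}\label{t:lines}
Let $K$ be a number field, and let $F\in K[x_1,\dots,x_n]$ be a non-singular cubic form with $n\ge 19$. Then the hypersurface $\cV$ defined by $F=0$ contains a line defined over $K$. Moreover, the variety $\cF$ of lines on $\cV$ satisfies weak approximation.
\end{thm}

The lines through a point of $\cV$ correspond to the common zeros of a quadratic and a cubic form in $n-2$ variables. In \cite{W,BDL,BCR} the cubic equation is solved on a linear space inside the quadric. For $n=19$ this leaves only eight variables, too few for the known theorems on cubic forms. We therefore return to the plan of \cite{BD} and solve both equations together by the circle method.

\begin{thm}\label{t:pair}
Let $C,Q\in K[x_1,\dots,x_m]$ be a cubic form and a non-singular quadratic form, with $m\ge17$. Suppose that $C=Q=0$ defines a smooth complete intersection $\cY\subseteq\PP^{m-1}$ of codimension two. Then $\cY$ satisfies the Hasse principle and weak approximation.
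\end{thm}

Over $\Q$, the Hasse principle for such intersections was proved for $m\ge29$ by Browning, Dietmann and Heath-Brown \cite{BDHB}. Recent preprints of Molla \cite{Mol} and of Arala, Bernert and Glas \cite{ABG} treat $m\ge28$ and $m\ge26$.

We use Heath-Brown's averaged van der Corput method \cite{HB} together with a Kloosterman refinement, a combination developed for quartic forms by Marmon and Vishe \cite{MV}. The modulus $\fq$ is chosen for the cubic equation alone. Differencing makes the quadratic phase linear, so the quadric does not enlarge the modulus, and we can still keep the condition $\fq\mid Q$ inside the differenced sum. There is very little room to spare, and most of the work goes into the shifts and frequencies at which square-root cancellation fails.

As in \cite{BD}, Lemma~3 of Br\"udern, Dietmann, Liu and Wooley \cite{BDLW} converts a rational line into a statement about primes.

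\begin{cor}
Given a non-singular integral cubic form $F$ in $n\ge19$ variables, one can find integers $c_1,\dots,c_n$ without a common factor such that $F(c_1p_1,\dots,c_np_n)$ vanishes for infinitely many tuples of primes $p_1,\dots,p_n$ that are not all equal.
\end{cor}

We also need lines over every completion. In \cite{BD} these were found over $\Q_p$ for $n\ge22$, and for $n\ge16$ when $p\ge19$. A short descent argument removes the condition on $p$.

\begin{prop}\label{p:local}
Over a finite extension of $\Q_p$, every cubic form in at least $16$ variables vanishes on a line.
\end{prop}

Theorem~\ref{t:lines} falls short of what is expected. Colliot-Th\'el\`ene's conjecture predicts the Hasse principle for $\cF$ when $n\ge7$ (see \cite{BCR}), so $16$ variables should be enough, while the examples in \cite{BD} show that $11$ are not. We do not determine the true bound, and we do not treat singular forms.

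\section{The construction of rational lines}

We deduce Theorem~\ref{t:lines} from Theorem~\ref{t:pair} and Proposition~\ref{p:local}. We use Zahid's theorem \cite{Z}: over a $p$-adic field whose residue field has more than $293$ elements, a cubic and a quadratic form in at least $14$ variables have a non-trivial common zero.

Let $x\in\cV$. In suitable coordinates $x=(1:0:\dots:0)$, the tangent hyperplane at $x$ is $x_2=0$, and
\[
F(x_1,0,y)=x_1Q(y)+C(y),\qquad y=(x_3,\dots,x_n).
\]
The variety $\cY_x$ given by $Q=C=0$ is the fibre over $x$ of the projection $\mathcal I\to\cV$, where $\mathcal I$ is the universal line over $\cF$. The variety $\cF$ is smooth and geometrically integral \cite{AK}, and hence so is $\mathcal I$. By \cite[Lemma~3.1]{BCR} and generic smoothness, there is a dense open set $\cV^\circ\subseteq\cV$ over which the projection is smooth, $Q$ is non-singular, and $\cY_x$ is a smooth complete intersection.

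There is a line on $\cV$ over every completion $K_v$. At finite places this is Proposition~\ref{p:local}. At infinite places it holds because a smooth cubic surface section has an odd number of lines.

Let $S$ be a finite set of places containing the infinite ones and all primes of norm at most $293$. Prescribe $\ell_v\in\cF(K_v)$ for $v\in S$. After moving $\ell_v$ slightly, we may suppose that it contains a point $x_v\in\cV^\circ(K_v)$. By Skinner \cite[Corollary~1]{Sk}, smooth cubic hypersurfaces of dimension at least $15$ over $K$ satisfy weak approximation. We may thus choose $x\in\cV^\circ(K)$ close to every $x_v$. By the implicit function theorem, $\cY_x(K_v)$ contains a line close to $\ell_v$ for each $v\in S$. By Zahid's theorem, $\cY_x(K_v)\ne\emptyset$ for $v\notin S$. Since $n-2\ge17$, Theorem~\ref{t:pair} gives a $K$-line through $x$ close to every $\ell_v$. This proves Theorem~\ref{t:lines}.

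\section{The construction of local lines}

Wooley \cite[Lemma~2.2]{W} showed how to descend a line over a quadratic extension when it passes through a rational point. With enough variables, this hypothesis can be arranged.

\begin{lem}\label{l:descent}
Let $k$ be a field of characteristic zero over which every cubic form in ten variables has a non-trivial zero. If a cubic form $F$ over $k$ in $n\ge16$ variables vanishes on a line over a quadratic extension $L$, then it vanishes on a line over $k$.
\end{lem}

\begin{proof}
Let $\Phi$ be the symmetric trilinear form attached to $F$, and let $F$ vanish on the two-dimensional space $W\subseteq L^n$. The condition $\Phi(W,W,y)=0$ imposes at most six $k$-linear equations on $y\in k^n$. It therefore has a solution $y\ne0$ with $F(y)=0$. If $y\notin W$, choose $x\in W\setminus\{0\}$ with $\Phi(x,y,y)=0$. Then $F$ vanishes on the span of $x$ and $y$. In either case we have an $L$-line through the $k$-point $y$. If this line is not defined over $k$, it spans a $k$-plane together with its conjugate. On that plane $F$ either vanishes or has a third linear factor, which is defined over $k$.
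\end{proof}

To prove Proposition~\ref{p:local}, pass to the unramified extension of degree $16$. The theorem of Lewis \cite{L} on cubic forms in ten variables gives a point, and Zahid's theorem gives a line through it. Now apply Lemma~\ref{l:descent} four times.

\section{Degenerate shifts}

The rest of the paper proves Theorem~\ref{t:pair}. Adding to $C$ the product of $Q$ and a general linear form, we may assume by Bertini's theorem that $C$ is non-singular, as in \cite{BDHB}. We may also assume that $C$ and $Q$ have coefficients in the ring of integers $\fo$.

Throughout, $\eps>0$ is small, and we usually write $\eps$ for a bounded multiple of it. Implied constants may depend on $\eps$ and on all fixed data. For a prime ideal $\fp$ we put $p=\Nm\fp$. We call $\fp$ \emph{large} if $p$ exceeds a suitable constant depending on $K,C,Q$ and $\eps$, and \emph{small} otherwise. A subset of an affine space \emph{has codimension at least $j$} if it lies in a closed subvariety of codimension at least $j$ and of bounded total degree. The loci below occur in algebraic families, so the bounds on their degrees are automatic.

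Let $H_C(h)$ and $H_Q$ be the Hessian matrices of $C$ and $Q$. The Hessian of $G=x_0Q(x)+C(x)$ at $(\lambda,h)$ is
\[
H_G(\lambda,h)=\begin{pmatrix}0&\nabla Q(h)^T\\ \nabla Q(h)&H_C(h)+\lambda H_Q\end{pmatrix}.
\]
Over a discrete valuation ring with uniformiser $\pi$, let $j_i(H)$ be the number of elementary divisors of a matrix $H$ that are divisible by $\pi^i$.

\begin{lem}\label{l:digits}
Work over $\C[[\pi]]$, or over $\fo_\fp$ with $\fp$ large. Let $H(y)$ be either $H_C(h)$ with $y=h$, or $H_G(\lambda,h)$ with $y=(\lambda,h)$ and $h\not\equiv0\pmod\pi$.
\begin{enumerate}[(a)]
\item The set of $y$ modulo $\pi$ with $j_1(H(y))=j$ has codimension at least $j$.
\item For fixed $y$ and $i\ge1$, the set of $g$ modulo $\pi$ with $j_{i+1}(H(y+\pi^ig))=j$ has codimension at least $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Over the algebraic closure of the residue field, the common zeros of all the quadratic forms $H(g)$ are the singular points of $C$, or of $G$. The form $C$ has none. Since $\cY$ is smooth, the only one for $G$ is $e_0=(1,0,\dots,0)$, and this is not in the kernel of $H_G(\lambda,h)$ when $h\ne0$. So on any $j$-dimensional subspace of $\ker H(y)$ the forms $H(g)$ have no non-trivial common zero. Their restrictions to that subspace therefore span a space of dimension at least $j$.

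At a point of corank exactly $j$ in an affine family of symmetric matrices, every tangent vector to the locus of corank $j$ gives a form vanishing on the kernel. This proves (a).

For (b), change basis so that $H(y)=\operatorname{diag}(H_1,\pi^iH_2)$, where $H_1$ is diagonal with entries of valuation less than $i$. Let $H_2'(g)$ be the lower right block of $H(g)$. Since $\pi^i H_1^{-1}\equiv0\pmod\pi$, taking the Schur complement shows that $j_{i+1}(H(y+\pi^ig))$ is the corank of $H_2+H_2'(g)$ modulo $\pi$. This block belongs to a subspace of $\ker H(y)$ modulo $\pi$, so the same tangent argument applies.
\end{proof}

At small primes and infinite places we use the following substitute.

\begin{lem}\label{l:lct}
Let $v$ be a place of $K$, with normalised absolute value $|\cdot|_v$. The set of $y$ in a fixed bounded subset of $K_v^m$ with $|\det H_C(y)|_v\le\Delta$ has measure $O_v(\Delta^{1-\eps})$.
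\end{lem}

\begin{proof}
If $y\in\C[[\pi]]^m$ and $\pi^e\mid\det H_C(y)$, then $j_1+\dots+j_e\ge e$. By Lemma~\ref{l:digits}, such $y$ form a set of codimension at least $e$ modulo $\pi^e$. Musta\c t\u a's formula \cite{Mus} for the log canonical threshold in terms of jet schemes shows that $\det H_C$ has threshold at least $1$. By a log resolution over $K$, the function $|\det H_C|_v^{\eps-1}$ is therefore locally integrable.
\end{proof}

Let $\cY(h)$ be the subvariety of $\cY$ on which $h\cdot\nabla C=h\cdot\nabla Q=0$. Let $s(h)$ be the dimension of the locus in $\cY(h)$ where the gradients of these four equations are dependent, with $\dim\emptyset=-1$.

\begin{lem}\label{l:sard}
In characteristic zero, and modulo every large prime, the set $\cK_b=\{h\in\A^m:s(h)\ge b-1\}$ has codimension at least $b$.
\end{lem}

\begin{proof}
Consider triples $(x,\nu,h)$ with $x\in\cY(h)$ and $\nu\in\PP^1$, such that $(\nu_1H_C(x)+\nu_2H_Q)h$ lies in the span of $\nabla C(x)$ and $\nabla Q(x)$. It suffices to show, in characteristic zero, that each irreducible component $\mathcal Z$ of this variety has dimension at most $m-1$.

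Put $\omega=\nu_1\nabla C(x)+\nu_2\nabla Q(x)$. Differentiating the equations $h\cdot\nabla C(x)=h\cdot\nabla Q(x)=0$ along a tangent vector to $\mathcal Z$ gives
\[
\dot h\cdot\omega+\dot x\cdot(\nu_1H_C(x)+\nu_2H_Q)h=0.
\]
The second term vanishes because $\dot x$ is tangent to $\cY$. Let $\cK$ be the closure of the image of $\mathcal Z$ in $\A^m$. By generic smoothness, $\omega$ annihilates $T_h\cK$ on the whole fibre over a general $h\in\cK$. Hyperplane sections of the smooth complete intersection $\cY$ have isolated singularities, so $[\omega]$ determines $(x,\nu)$ up to finitely many choices. The fibre thus has dimension at most $m-\dim\cK-1$.
\end{proof}

\section{A counting lemma}

Let $d=[K:\Q]$ and $V=K\otimes\R=\prod_{v\mid\infty}K_v$. For $z\in V$, write $|z|$ for the vector of the ordinary moduli of its components. For a vector $\rho=(\rho_v)$ of positive reals, put $\Nm\rho=\prod\rho_v^{[K_v:\R]}$. Operations and inequalities are taken componentwise, and real numbers are embedded diagonally. A \emph{box of radius $\rho$} is a translate of $\{|z|\le\rho\}$, or a product of such sets. Whatever its shape, such a box in $V$ contains $O(1+\Nm\rho/\Nm\fa)$ elements of a fractional ideal $\fa$. If it is centred at $0$, it contains $\gg\Nm\rho/\Nm\fa$ elements, and $O(\Nm\rho/\Nm\fa)$ non-zero ones. From now on $B$ is a large real number and $P=B^d$.

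Let $\cS\subseteq\fa^k$ lie in a box of radius $\rho$. Let $k\ge j_1\ge\dots\ge j_e\ge0$. We say that $\cS$ has \emph{type $(j_i)$ at $\fp$} if, for each $i\le e$, it meets
\[
O\big(p^{\eps e}p^{(k-j_1)+\dots+(k-j_{i-1})}\big)
\]
classes modulo $\fp^{i-1}\fa$, and within each class its $i$th $\fp$-adic digits form a set of codimension at least $j_i$. For small $\fp$ the second condition is automatic. For large $\fp$ it implies the first.

Let $t_{v,1}\ge\dots\ge t_{v,k}\ge1$. We say that $\cS$ has \emph{type $(t_{v,l})$ at the infinite place $v$} if, for each $1\le\Lambda\le t_{v,1}$, its image in $K_v^k$ is covered by
\[
\ll P^\eps\Big(\prod_{l\le k}\frac{\Lambda}{\min(\Lambda,t_{v,l})}\Big)^{[K_v:\R]}
\]
balls of radius $\rho_v/\Lambda$. We write $t_l=(t_{v,l})_v$. The next lemma extends a counting principle for square-free moduli used by Browning and Heath-Brown \cite{BHB}.

\begin{lem}\label{l:count}
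Suppose that $X=\Nm\rho/\Nm\fa\ge1$ and $\Nm\fq\le P^2$. Suppose that $\cS$ has type $(t_{v,l})$ at each $v\mid\infty$, and a type $(j_{\fp,i})$ of length at most $e$ at each $\fp^e\,\|\,\fq$. Then
\[
\#\cS\ll P^\eps\prod_{l\le k}\frac{X}{\min(X,d_l)},\qquad\text{where}\quad d_l=\Nm t_l\prod_{\fp\mid\fq}p^{\#\{i\,:\,j_{\fp,i}\ge l\}}.
\]
\end{lem}

\begin{proof}
The $d_l$ are non-increasing. Let $s$ be the number of them that exceed $X$, and put $t_{k+1}=1$. We cover $\cS$ by cells, each the intersection of a class modulo $\fb\fa$ with a box of radius $\rho/\Lambda$. Put $Z=\Nm\fb\,\Nm\Lambda$.

Start with $\Lambda=t_{s+1}$, and let $\fb$ contain one factor $\fp$ for each digit with $j_{\fp,i}>s$. Then $Z\le X$. If $s\ge1$, increase $\Lambda$ continuously towards $t_s$, and then adjoin to $\fb$, in order, the digits with $j_{\fp,i}=s$. Stop at the last moment at which $Z\le X$. The number of cells needed is now
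\[
\ll P^\eps Z^{k-s}\prod_{l>s}d_l^{-1}.
\]
It remains to show that a cell contains $O((X/Z)^{k-s})$ points of $\cS$. This is clear if $s=0$ or $Z=X$. Otherwise the next digit belongs to a prime with $X/Z<p$, and it lies in a set of codimension at least $s$. Each coordinate takes $O(X/Z)$ values in the cell, and is determined by that digit up to $O(1)$ choices. A variety of dimension at most $k-s$ and bounded degree has $O((X/Z)^{k-s})$ points in such a product set.
\end{proof}

\section{Complete exponential sums}

We quote three estimates over a finite field with $p$ elements and large characteristic. Here $\psi$ is a non-trivial additive character. The implied constants depend only on the numbers of variables and equations and on the degrees.

\begin{enumerate}[(E1)]
\item If $f$ is a cubic polynomial in $k$ variables with non-singular leading form, then $\sum_x\psi(f(x))\ll p^{k/2}$.
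\item Let $f_1,\dots,f_r$ be polynomials of degree $2$ or $3$ in $k\ge r+10$ variables. Suppose that their leading forms define a complete intersection of codimension $r$ in $\PP^{k-1}$, with singular locus of dimension $s\le1$. Then, for every $u$,
\[
\sum_{f_1(x)=\dots=f_r(x)=0}\psi(u\cdot x)=p^{k-r}\one_{u=0}+O(p^{(k-r+s+2)/2}).
\]
\item Let $\mathcal X\subseteq\A^k$ be closed, of dimension at most $r$. Then there are sets $\cU_j\subseteq\A^k$ of codimension at least $j$ such that $\sum_{x\in\mathcal X}\psi(u\cdot x)\ll p^{(r+j)/2}$ for $u\notin\cU_{j+1}$.
\end{enumerate}

The first is due to Deligne \cite[Th\'eor\`eme~8.4]{Del}. The second follows from Hooley and Katz \cite{Hoo} for $u=0$, and from Katz \cite[Theorem~4]{Katz} for $u\ne0$, since a hyperplane section of the variety at infinity has singular locus of dimension at most $s+1$. The third is the uniform version of the stratification of Katz--Laumon \cite{KL} and Fouvry--Katz \cite{FK}; see also \cite{BKW}. Indeed, the Fourier transform of $\overline\Q_\ell[r]$ on $\mathcal X$ is semiperverse, so the cohomology of the sum in degrees at least $r+j$ is supported in codimension at least $j$. The Betti numbers and the degrees of these supports are bounded by \cite{QST}.

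Now let $\psi$ be a primitive additive character modulo $\fp^e$. If $f$ is a quadratic polynomial in $k$ variables with Hessian $H$, then squaring gives
\begin{equation}\label{e:gauss}
\Big|\sum_{x\bmod\fp^e}\psi(f(x)+u\cdot x)\Big|\le p^{(ek+j_1(H)+\dots+j_e(H))/2}.
\end{equation}
If the sum is non-zero for both $u$ and $u'$, then $u-u'$ annihilates the kernel of $H$ modulo $\fp^e$. Hence, for $i\le e$,
\begin{equation}\label{e:support}
Hy\equiv0\pmod{\fp^i}\quad\Longrightarrow\quad(u-u')\cdot y\equiv0\pmod{\fp^i}.
\end{equation}
In particular, the support in $u$ has type $(j_i(H))$.

Let $c_\fq$ denote the Ramanujan sum modulo $\fq$. We shall meet the sums
\[
A(h,u)=\sum_{x\bmod\fp^e}g(x+h)\overline{g(x)}\psi(u\cdot x)
\]
in three cases, where $\xi$ is a unit:
\begin{enumerate}[(I)]
\item $g(x)=\psi(\xi C(x))$, with $\fp$ and $e$ arbitrary;
\item $g(x)=c_{\fp^e}(C(x))\one_{\fp^e\mid Q(x)}$, with $\fp$ large and $e\le2$;
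\item $g(x)=\psi(\xi C(x))\one_{\fp^e\mid Q(x)}$, with $\fp$ large and $e\ge3$.
\end{enumerate}

The expected size of $A$ is $p^{em/2}$. We record, digit by digit, how much larger it can be and how rarely this happens. A \emph{pattern} with triples $(a_i,b_i,c_i)_{i\le e}$ is $p^{(em+a_1+\dots+a_e)/2}$ times the indicator of a set of $(\lambda,h,u)$ modulo $\fp^e$ with two properties. The pairs $(\lambda,h)$ in the set have type $(b_i)$, and for each such pair the vectors $u$ have type $(c_i)$. The auxiliary scalar $\lambda$ matters only in case (III).

\begin{lem}\label{l:sums}
Up to a constant factor, $|A(h,u)|$ is bounded by the average over $\lambda$ of a sum of $(e+1)^{O(1)}$ functions of the following kinds.

In case {\rm(I)} they are patterns all of whose triples have the form $(a,a,a)$.

In case {\rm(II)} with $e=1$, they are patterns with one of the triples
\begin{equation}\label{e:triples}
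(a,a-1,a)\quad(1\le a\le4),\qquad(4,6,0),\qquad(a,a,a)\quad(0\le a\le m).
\end{equation}
For $e=2$ they are $p^{2+(m+a)/2}$ times a pattern modulo $\fp$ with a triple $(a,b,c)$ from \eqref{e:triples}.

In case {\rm(III)} they are patterns of one of three shapes:
\begin{enumerate}[(i)]
\item $r<e$ copies of $(m,m+1,m)$, followed by triples of the form $(j-1,j,j)$;
\item $r<e$ copies of $(m,m+1,m)$, then $(0,m,0)$, then copies of $(0,0,0)$;
\item $r\le e$ copies of $(m-2,m,m)$, followed by copies of $(0,m,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Case {\rm(I)}.} Apply \eqref{e:gauss} and \eqref{e:support} with $H=\xi H_C(h)$, and sort the $h$ by the sequence $(j_i(H))$. For large $\fp$, each resulting set has type $(j_i)$ by Lemma~\ref{l:digits}. For small $\fp$ we use Lemma~\ref{l:lct}: every lift of such an $h$ modulo $\fp^i$ has Hessian determinant divisible by $\fp^{j_1+\dots+j_i}$.

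\emph{Case {\rm(III)}.} Here $A$ is the average over $\lambda$ of
\begin{equation}\label{e:border}
p^{-e}\sum_{x_0,x}\psi\Big(\xi\big(C(x+h)-C(x)+\lambda Q(x)+x_0(Q(x+h)-Q(x))\big)+u\cdot x\Big).
\end{equation}
The phase is quadratic in $(x_0,x)$, with Hessian $\xi H_G(\lambda,h)$. Let $r\le e$ be maximal with $\fp^r\mid(\lambda,h)$. The sum vanishes unless $\fp^r\mid u$.

Suppose that $r<e$ and $\fp^{r+1}\nmid h$. By \eqref{e:gauss}, the expression \eqref{e:border} is at most $p^{em/2}\prod_ip^{(j_i-1)/2}$, where $j_i=m+1$ for $i\le r$. Lemma~\ref{l:digits}, applied to $\pi^{-r}(\lambda,h)$, gives the type of $(\lambda,h)$. The kernel of $H_G(\pi^{-r}(\lambda,h))$ modulo $\fp$ does not contain $e_0$, so it projects injectively to the $x$-coordinates. Thus \eqref{e:support} imposes $j_i$ conditions on the $i$th digit of $u$ for $i>r$. This is shape (i).

Suppose that $r<e$ and $\fp^{r+1}\mid h$. For fixed $x_0$, the Hessian in $x$ is $\pi^r$ times an invertible matrix. So \eqref{e:border} is at most $p^{(e+r)m/2}$, which gives shape (ii).

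The remaining term has $r=e$. Its weight in the average is $p^{-e}$, so it contributes $p^{em-e}\one_{\fp^e\mid(h,u)}$. Viewed as a function independent of $\lambda$, this has shape (iii).

\emph{Case {\rm(II)}, $e=1$.} For either value of $e$ we have
\begin{equation}\label{e:expand}
A=p^{-2e}\sum_{\xi,\xi',\zeta,\zeta'}\sum_x\psi\big(\xi C(x+h)+\xi'C(x)+\zeta Q(x+h)+\zeta'Q(x)+u\cdot x\big),
\end{equation}
where $\xi,\xi'$ run over units. Let $e=1$. By (E1), the terms with $\xi+\xi'\ne0$ contribute $O(p^{(m+4)/2})$. The other terms give $p^{-1}$ times the sum of \eqref{e:border} over $\xi$ and $\lambda$.

If $h\ne0$, the corank $j$ of $H_G(\lambda,h)$ is at most $1$ unless $\det(H_C(h)+\lambda H_Q)=0$. This equation has at most $m$ roots $\lambda$. A root with $j\ge2$ contributes $O(p^{(m+j-1)/2})$. It occurs only for $h$ in a set of codimension at least $j-1$, by Lemma~\ref{l:digits}(a). It contributes only if $u/\xi$ lies in a fixed affine space of codimension $j$, and so only if $u$ lies in a linear space of codimension at least $j-1$. If $h=0$, the only exceptional contribution is $O(p^m\one_{u=0})$. Hence
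\begin{equation}\label{e:crude}
A\ll p^{(m+4)/2}+\big(\text{a sum of patterns with triples }(a,a,a)\big).
\end{equation}
This suffices for $h\in\cK_6$, using the triple $(4,6,0)$.

Let $h\notin\cK_6$, so that $h\ne0$ and $\cY(h)$ is a complete intersection of codimension four. Write $c_\fp(C)=p\one_{C=0}-1$. Then $A$ is a combination, with coefficients $p^2,-p,-p,1$, of sums of $\psi(u\cdot x)$ over four varieties in the hyperplane $Q(x+h)=Q(x)$. Their dimensions are $m-4$, $m-3$, $m-3$ and $m-2$. At infinity the first is $\cY(h)$. The others are hyperplane sections of $\cY$ or of the quadric, and have at most isolated singularities.

If $u$ is constant on the hyperplane, the four main terms in (E2) cancel. Thus, for $0\le a\le3$, we have $A\ll p^{(m+a)/2}$ whenever $h\notin\cK_a$. By (E3), the same bound holds for $u$ outside a set $\cU_{a+1}$ of codimension at least $a+1$, depending on $h$. Take the least $a\le3$ for which one of these alternatives holds. If there is none, take $a=4$ and use \eqref{e:crude}. For $a\ge1$, minimality gives $h\in\cK_{a-1}$ and $u\in\cU_a$, as required.

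\emph{Case {\rm(II)}, $e=2$.} Sum \eqref{e:expand} over the second digits of all the variables. This shows that $p^{-m}|A|$ is at most the number of solutions modulo $\fp$ of
\[
C(x)=Q(x)=0,\qquad \xi\nabla C(x+h)+\xi'\nabla C(x)+\zeta\nabla Q(x+h)+\zeta'\nabla Q(x)=-u.
\]
These form a fibre of a map from a variety of dimension $m+2$. So $A\ll p^{m+2+a'}$, where $0\le a'\le m$ and the set of $u$ with $a'\ge a$ has codimension at least $a$.

For $\fp\nmid h$ there is a second bound. Restrict $x$ to the hyperplane $Q(x+h)\equiv Q(x)$ modulo $\fp^2$, and detect $\fp^2\mid Q(x)$ by an average over $\zeta$. For each $\xi,\xi',\zeta$, the sum over $x$ is at most $p^{m-1}$ times the number of critical points on the hyperplane modulo $\fp$.

If $\fp\nmid\xi+\xi'$, there are $O(p^\iota)$ critical points. Here $\iota=1$ if the section of $C=0$ by $\nabla Q(h)\cdot x=0$ is singular, and $\iota=0$ otherwise; recall that its singularities are isolated. The condition $\iota=1$ puts $h$ on a hypersurface. For the $O(p^3)$ pairs with $\fp\mid\xi+\xi'$, there are at most $p^j$ critical points, where $j$ is the corank of $H_G(\zeta/\xi,h)$. The average of this over $\zeta$ is $O(p+p^{J-1})$, where $J$ is the largest such corank. Therefore $A\ll p^{m+2+a''}$, with $a''=\max(1+\iota,J-1)$. For $\fp\mid h$ put $a''=m$.

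The set of $h$ with $a''\ge a$ has codimension at least $a-1$ for $a\le2$, and at least $a$ for $a\ge3$. Taking $a=\min(a',a'')$ completes the proof.
\end{proof}

\section{The differenced sum}

Let $\fd$ be the different of $K$, put $\mathrm e(z)=\exp(2\pi i\operatorname{Tr}z)$, and normalise the measure on $V$ so that $\TT=V/\fd^{-1}$ has mass $1$. The \emph{denominator} of $\gamma\in K$ is the ideal $\{q\in\fo:q\gamma\in\fd^{-1}\}$. Fix a smooth, compactly supported function $w\ge0$ on $V^m$.

Let $\fq=\fq_0\fq_1\fq_3$ with pairwise coprime factors, where $\fq_1$ is cube-free, $\fq_3$ is cube-full, and all primes dividing $\fq_1\fq_3$ are large. Let $\gamma$ have denominator $\fq_0\fq_3$, let $z\in V$ and $\theta\in\TT$, and put
\[
f(x)=w(x/B)\,c_{\fq_1}(C(x))\,\one_{\fq_1\fq_3\mid Q(x)}\,\mathrm e\big((\gamma+z)C(x)+\theta Q(x)\big).
\]
For a radius $D\le B$ with $\Nm D\ge1$, define
\[
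\cA=(P\,\Nm D)^{-m}\sum_{\substack{h\in\fo^m\\|h|\le D}}\Big|\sum_{x\in\fo^m}f(x+h)\overline{f(x)}\Big|.
\]
Finally, set
\[
T'=1+|z|B^2D,\qquad M=\Nm\fq\,\Nm T',\qquad U=1+M/P,\qquad \Xi=\frac{\Nm\fq_1}{\Nm\rad(\fq_1\fq_3)}.
\]

\begin{prop}\label{p:key}
Suppose that $M\le P^2$.
\begin{enumerate}[(a)]
\item Let $\sigma\le\frac12$ and $0\le\tau\le\frac16$ satisfy $\sigma+\tau\ge\frac12-\frac1{100m}$. Suppose that $M^\sigma\ll P^\eps\Nm D$ and $M^\tau\ll P^\eps U$. Then
\[
\cA\ll P^\eps\,\Xi^2U^mM^{\kappa-m/2},\qquad\kappa=\max_{1\le a\le4}\big(a/2-(a-1)\sigma-a\tau\big).
\]
\item If $D=B$ and $M\le P$, then $\int_\TT\cA\,d\theta\ll P^{\eps-1}\Xi^2M^{(3-m)/2}$.
\item If $D=B$, $M\le P$ and $\fq=\fq_0$, then $\cA\ll P^\eps M^{-m/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Poisson summation and the Chinese remainder theorem, the sum over $x$ is
\[
\ll P^m\,\Nm\fq^{-m}\sum_{u\in((\fq\fd)^{-1})^m}|I(h,u)|\prod_{\fp^e\|\fq}|A_{\fp^e}(h,u)|.
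\]
Here $u$ is identified locally with a vector modulo $\fp^e$. The factors at $\fq_0$, $\fq_1$ and $\fq_3$ fall under cases (I), (II) and (III), and
\[
I(h,u)=\int w(y+h/B)w(y)\,\mathrm e\big(\tfrac12zB^2y^TH_C(h)y+B(z\nabla C(h)+\theta\nabla Q(h)-u)\cdot y\big)\,dy.
\]
At each infinite place, diagonalise $zB^2H_C(h)$ by an orthogonal or unitary change of variables. Let $\nu_1\le\dots\le\nu_m$ be its singular values. The one-variable Gaussian bound gives $I\ll\prod_l\Nm(1+\nu_l)^{-1/2}$. Integration by parts lets us restrict $u-z\nabla C(h)-\theta\nabla Q(h)$ to a rotated product of boxes with radii $B^{\eps-1}(1+\nu_l)$. The error is \emph{negligible}, meaning smaller than any fixed power of $P^{-1}$.

Sort the $h$ into $O(P^\eps)$ dyadic classes on which $T'/(1+\nu_l)\asymp t_l\ge1$. On such a class
\[
I\ll(\Nm T')^{-m/2}\prod_l(\Nm t_l)^{1/2},
\]
and the relevant $u$ have type $(t_l)$ in a box of radius $B^{\eps-1}T'$. The $h$ have type $(t_l)$ in their box of radius $D$. This is trivial at a place where $T'_v\le2$. At any other place, the singular values of $H_C(h/D)$ are $O(1/t_{v,l})$. On the $\Lambda^{-1}$-neighbourhood of the points $h/D$ we then have $|\det H_C|\ll\prod_l\min(\Lambda,t_{v,l})^{-1}$, and Lemma~\ref{l:lct} applies.

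Insert Lemma~\ref{l:sums} and expand the product into $O(P^\eps)$ terms. The average over $\lambda$ modulo $\fq$ is an average of averages over boxes of radius $D$. We apply Lemma~\ref{l:count} first to $u$, and then to $(\lambda,h)$ with $t_{m+1}=1$. If $M\le P$, we simply use that there are $O(P^\eps)$ vectors $u$.

In each application, let $\tilde d_l$ be defined like $d_l$, except that a prime with $\fp^2\,\|\,\fq_1$ is counted twice. Then $\tilde d_l\ll M$ and $d_l\ge\tilde d_l^{1/2}$. Hence
\[
\min(\Nm D,d_l)\gg P^{-\eps}\tilde d_l^{\,\sigma},\qquad\min(U,d_l)\gg P^{-\eps}\tilde d_l^{\,\tau}.
\]
These bounds are multiplicative. Put $E(a,b,c)=a/2-b\sigma-c\tau$. Each term of $\cA$ is therefore
\begin{equation}\label{e:term}
\ll P^\eps U^mM^{-m/2}\prod_l(\Nm t_l)^{1/2-\sigma-\tau}\prod_{\fp^e\|\fq}p^{E_\fp}.
\end{equation}
Here $E_\fp$ is the sum of $E$ over the triples at $\fp$, except that $E_\fp=2+2E(a,b,c)$ when $\fp^2\,\|\,\fq_1$.

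The hypotheses of (a) give $\kappa\ge1/3$, $\sigma>0.33$, and $E(a,a,a)<0.02$ for $a\le m+1$. So the infinite places contribute $O((\Nm T')^\kappa)$, and $E\le\kappa$ for every triple in cases (I) and (II). In case (III) we have
\begin{align*}
E(m,m+1,m)&<-0.31,& E(j-1,j,j)&<-0.48,\\
E(m-2,m,m)&<-0.98,& E(0,m,0)&<-5.
\end{align*}
As $e\ge3$, each of the three shapes has $E_\fp\le-1\le e\kappa-2$. This proves (a).

For (c), take $\sigma=1/2$ and $\tau=0$ in \eqref{e:term}. All the exponents in the two products then vanish.

For (b), take the same $\sigma$ and $\tau$, so that $\kappa=1/2$. The argument bounds the number of $u$ by $O(P^\eps)$ and is otherwise independent of $\theta$. If $h\ne0$, some $\partial_iQ(h)$ is non-zero, and multiplication by it preserves the measure on $\TT$. So the set of $\theta$ for which any $u$ occurs has measure $O(P^\eps M/P)$, and we gain this factor. The shift $h=0$ contributes $O(P^{-m}M^2)$ to $\cA$, which is acceptable because $\Xi\ge M^{-1}$.
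\end{proof}

\section{The circle method}

We can now prove Theorem~\ref{t:pair}. Suppose that $\cY$ has points over every completion, and prescribe finitely many of them, including one at each infinite place. Choose a class $x^*$ modulo an ideal $\fn$ that closely approximates integral representatives of the finite ones. Take $w$ positive at a representative of the infinite ones and supported very near it. Then $(C,Q)$ is a submersion near the support of $w$. It suffices to show that
\begin{equation}\label{e:asymp}
\mathcal N=\sum_{\substack{x\equiv x^*\ (\fn)\\C(x)=Q(x)=0}}w(x/B)=(c+o(1))P^{m-5}
\end{equation}
with $c>0$. Put
\[
S(\alpha,\beta)=\sum_{x\equiv x^*\ (\fn)}w(x/B)\,\mathrm e(\alpha C(x)+\beta Q(x)),\qquad S(\alpha)=\int_\TT S(\alpha,\beta)\,d\beta.
\]
The congruence condition is a fixed combination of linear phases, and these disappear on differencing. We shall therefore ignore it in upper bounds.

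\subsection*{A partition of unity}
We use a variant of the $\delta$-symbol of \cite{DFI}; for number fields see also \cite{BV}. Put
\[
\eta=\frac1{1000m},\qquad\mu_0=\frac65-\eta,\qquad r=B^{\mu_0},\qquad R=P^{\mu_0}.
\]
For $\alpha\in V$, the points $(q/r,(q\alpha-a)r)$ with $q\in\fo$ and $a\in\fd^{-1}$ form a lattice in $V^2$ that is self-dual for the symplectic pairing. Let $\phi$ be a Schwartz function with $\phi(0)=0$ whose symplectic Fourier transform has $\hat\phi(0)=1$. By Poisson summation, the sum of $\Psi=\phi-\hat\phi$ over the non-zero lattice points equals $1$.

Truncate $\Psi$ to the box of radius $B^\eps$, which removes the terms with $q=0$. Grouping the others by $\gamma=a/q$ gives, up to a negligible error,
\begin{equation}\label{e:unity}
1=\sum_{\gamma\in K}\varpi_\fq(\alpha-\gamma),\qquad \varpi_\fq(z)=\sum_{q\in\fq\setminus\{0\}}\Psi(q/r,qzr),
\end{equation}
where $\fq$ is the denominator of $\gamma$.

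Put $M_0=\Nm\fq\,\Nm(1+|z|r^2)$. The sum $\varpi_\fq(z)$ has $O(P^\eps R/M_0)$ non-zero terms, so it vanishes unless $M_0\ll P^\eps R$. Suppose that $M_0\le P^{-2\eps}R$. Minkowski's theorem gives $q\in\fq\setminus\{0\}$ with $|q/r|+|qzr|\ll B^{-2\eps}$. For any pair $(q',a')$ contributing to \eqref{e:unity} at $\alpha=\gamma+z$, the element $q'q\gamma-qa'$ of $\fd^{-1}$ is $O(B^{-\eps})$, and hence zero. So only $\gamma$ contributes, and $\varpi_\fq(z)=1$ up to a negligible error. In all cases, therefore, $\varpi_\fq(z)\ll P^{3\eps}$. We obtain
\begin{equation}\label{e:delta}
\mathcal N=\sum_\fq\int_V\varpi_\fq(z)S_\fq(z)\,dz+O(1),
\end{equation}
where $S_\fq(z)$ is the sum of $S(\gamma+z)$ over the $\gamma\in K/\fd^{-1}$ with denominator $\fq$.

Divide the range of $z$ into $O(P^\eps)$ dyadic regions on which $1+|z|B^3\asymp T$, with $T\ge1$. The support of $\varpi_\fq$ gives
\begin{equation}\label{e:range}
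\Nm\fq\ll P^\eps R,\qquad\Nm\fq\,\Nm T\ll P^{3+\eps}/R.
\end{equation}

\subsection*{The range $\Nm\fq\,\Nm T>P^{0.61}$}
Let $\fq_0$ be the part of $\fq$ composed of small primes; this determines $\fq_1$ and $\fq_3$. Choose $T_1$ with $1\le T_1\le T$ and
\[
M_1:=\Nm\fq\,\Nm T_1=\min\big(\Nm\fq\,\Nm T,\ \max(R,\Nm\fq)\big),
\]
and put $D=BT_1/T$. By \eqref{e:range} there are two possibilities:
\begin{equation}\label{e:cases}
R\le M_1\ll P^\eps R\ \text{ and }\ \Nm D\gg R^2P^{-2-\eps},\qquad\text{or}\qquad M_1<R\ \text{ and }\ D=B.
\end{equation}

Let $\Sigma(x)=w(x/B)\one_{Q(x)=0}\,c_\fq(C(x))\,\mathrm e(zC(x))$ be the summand of $S_\fq(z)$. Let $\mathcal H$ be the set of $h\in\fo^m$ with $|h|\le D/2$, so that $\#\mathcal H\asymp(\Nm D)^m$. Then
\[
\#\mathcal H\cdot S_\fq(z)=\sum_{x\in\fo^m}\Sigma_x(z),\qquad\Sigma_x(z)=\sum_{h\in\mathcal H}\Sigma(x+h).
\]
As a function of $z$, the sum $\Sigma_x$ has frequencies $C(x)+O(B^2D)$. Group the $x$ according to the position of $C(x)$ in a tiling of $V$ at scale $B^2D$. If $\Sigma_x\ne0$, then $x$ is within $D$ of a zero of $Q$ in the support of $w(\cdot/B)$. Since $(C,Q)$ is a submersion, the relevant $x$ in one group are covered by $O((P/\Nm D)^{m-2})$ boxes of radius $D$. There are thus $O(P^{m-2}(\Nm D)^2)$ of them.

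Cover the dyadic region by $O(\Nm T_1)$ boxes of radius $(B^2D)^{-1}$, with centres $z_0$ in the region. Majorise each box by $\chi((z-z_0)B^2D)$, where $\chi\ge0$ is a fixed Schwartz function with compactly supported Fourier transform. For this weight, each group is orthogonal to all but $O(1)$ others. By Cauchy's inequality within the groups,
\[
\int\chi\,|S_\fq|^2\,dz\ll P^{m-2}(\Nm D)^{2-2m}\int\chi\sum_x|\Sigma_x|^2\,dz.
\]
Now $\Sigma(x)=\sum_\gamma\int_\TT f(x)\,d\theta$, where $\gamma$ runs over the classes with denominator $\fq_0\fq_3$. Another application of Cauchy's inequality gives
\[
\sum_x|\Sigma_x|^2\ll\Nm(\fq_0\fq_3)^2P^m(\Nm D)^{2m}\max_\gamma\int_\TT\cA\,d\theta.
\]
Only $z$ with $|z-z_0|\le B^\eps(B^2D)^{-1}$ matter. For these, the quantity $M$ of Proposition~\ref{p:key} is $M_1P^{O(\eps)}$. Let $\cA^*$ be the supremum of $\int\cA\,d\theta$ over these $z$ and all $\gamma$. The region has measure $O(\Nm T/P^3)$, so up to a negligible error its contribution to \eqref{e:delta} is
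\begin{equation}\label{e:piece}
\ll P^{m-3+\eps}\frac{M_1}{\Nm\fq_1}\sqrt{\cA^*}
\ll\frac{P^{m-5+\eps}}{\Nm\rad\fq}\big(P^4M_1^2\,\Xi^{-2}\cA^*\big)^{1/2}.
\end{equation}

Write $M=P^\mu$. We bound the exponent of $P$ in the last bracket, up to $O(\eps)$. The bounds improve as $m$ grows, so we compute them with $m=17$.

In the first case of \eqref{e:cases}, use Proposition~\ref{p:key}(a) with $\tau=1-1/\mu_0$ and $\sigma=2\tau$. Then $\kappa=2-10\tau$, and the exponent is
\[
4+2\mu_0+17(\mu_0-1)-\tfrac{17}2\mu_0+(10-8\mu_0)=\tfrac52\mu_0-3=-\tfrac52\eta.
\]
In the second case with $\mu\ge1$, use part (a) with $\sigma=1/2$ and $\tau=1-1/\mu$. Then $\kappa=1/2-\tau$, and the exponent is
\[
4+2\mu+17(\mu-1)-\tfrac{17}2\mu+(1-\tfrac12\mu)=10\mu-12\le-10\eta.
\]
In the second case with $\mu<1$, part (b) gives the exponent
\[
4+2\mu-1-7\mu=3-5\mu\le-0.05.
\]
Finally, $\sum_{\Nm\fq\le P^2}(\Nm\rad\fq)^{-1}\ll P^\eps$. So the whole range contributes $O(P^{m-5-\eta})$.

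\subsection*{The range $\Nm\fq\,\Nm T\le P^{0.61}$}
Here $\varpi_\fq(z)=1$ up to a negligible error. Write $\alpha=\gamma+z$ and $M=\Nm\fq\,\Nm T$. Van der Corput differencing and Proposition~\ref{p:key}(c), with $\fq_0=\fq$, give
\begin{equation}\label{e:first}
S(\alpha,\beta)\ll P^{m+\eps}M^{-m/4}.
\end{equation}

For a second bound we difference by multiples of $\fq$, following \cite{BDHB}. Use shifts $h\in\fq^m$ with $|h|\le B^{1-2\eps}/T$. They remove the phase $\gamma C$, and they turn $zC$ into a function of $x/B$ with bounded derivatives. The differenced sum is thus negligible unless each $y=\partial_iQ(h)$ satisfies
\[
y\in\fq,\qquad|y|\ll B^{1-2\eps}/T,\qquad|\beta y-b|\le B^{\eps-1}\quad\text{for some }b\in\fd^{-1}.
\]
For two solutions, $yb'-y'b\in\fd^{-1}$ is $O(B^{-\eps})$ and hence zero. So all solutions with $y\ne0$, if there are any, have the same ratio $\gamma'=b/y$. Let $\fq\fr$ be the least common multiple of the denominators of $\gamma$ and $\gamma'$, and put
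\[
z'=\beta-\gamma',\qquad L=\Nm\fr\,\Nm(1+|z'|B^2/T).
\]
Then $y\in\fq\fr$ and $|y|\ll B^{1+\eps}/(T+|z'|B^2)$. There are therefore $O(P^{1+\eps}/(ML))$ non-zero $y$, and in particular $L\ll P^2$. Since $Q$ is non-singular, the $m$ values $\partial_iQ(h)$ determine $h$. It follows that
\begin{equation}\label{e:second}
S(\alpha,\beta)\ll P^{m+\eps}\big((M/P)^{m/2}+L^{-m/2}\big),
\end{equation}
where the last term is omitted if $\gamma'$ does not exist.

The $\alpha$ in the present range have measure $O(P^{1.22-3+\eps})$. So the first term in \eqref{e:second} contributes $O(P^{m-5.09})$, because $1.22-3-0.39\cdot8.5=-5.095$. For the second term we use \eqref{e:first} and
\begin{equation}\label{e:mix}
\min(M^{-m/4},L^{-m/2})\le M^{-51/16}L^{-17/8}.
\end{equation}
Given $\fq$ and $\fr$, there are at most $\Nm(\fq^2\fr)$ pairs $(\gamma,\gamma')$. Hence the $(\alpha,\beta)$ with $M$ and $L$ in given dyadic ranges have measure $O(P^{\eps-5}M^3L^2)$. For fixed $\delta>0$, those with $\max(M,L)>P^\delta$ thus contribute $O(P^{m-5-\delta/8+\eps})$.

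All remaining pairs lie on the major arcs
\[
\Nm(\fq\fr)\le P^{3\delta},\qquad|z|\le P^{3\delta}B^{-3},\qquad|z'|\le P^{3\delta}B^{-2}.
\]
These are disjoint when $\delta$ is small in terms of $d$, and they have measure $P^{-5+O(\delta)}$. On them, summation over residue classes gives
\[
S(\alpha,\beta)=c_KP^m\,\mathfrak s(\gamma,\gamma')J(B^3z,B^2z')+O(P^{m+O(\delta)}/B).
\]
Here $c_K>0$ is a constant, $\mathfrak s(\gamma,\gamma')$ is the mean value of $\one_{x\equiv x^*(\fn)}\mathrm e(\gamma C(x)+\gamma'Q(x))$ on $\fo^m$, and
\[
J(z,z')=\int w(y)\,\mathrm e(zC(y)+z'Q(y))\,dy.
\]

The push-forward of $w$ under $(C,Q)$ is smooth, compactly supported and positive at the origin. So $J$ is a Schwartz function with positive integral. Next, apply \eqref{e:first} with $z=z'=0$ and with $B$ a large power of $\Nm(\fq\fr)$. This gives $\mathfrak s\ll\Nm(\fq\fr)^\eps\Nm\fq^{-m/4}$. Differencing the complete sum by $h\in\fq^m$ gives $\mathfrak s\ll\Nm\fr^{-m/2}$. By \eqref{e:mix}, the singular series $\sum\mathfrak s(\gamma,\gamma')$ converges absolutely. It is the product of the $\fp$-adic densities. Each of these is positive by Hensel's lemma, since $\cY$ is smooth and has a local point in the prescribed class. This proves \eqref{e:asymp}, and with it Theorems~\ref{t:pair} and~\ref{t:lines}.

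\end{document}
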